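# Escape through a nonconvex mesh, and the sharp threshold for unique positive semidefinite solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimum of $|Ax|^2$ over an arbitrary subset of the unit sphere of $\mathbb R^N$, up to $o(N)$, when $A$ is a Gaussian or random sign matrix. Gordon's theorem bounds this minimum in terms of one Gaussian vector, and is sharp for convex cones. Our formula uses one Brownian motion and needs no convexity, symmetry or product structure. As an application, we find the sharp threshold at which Gaussian measurements determine every positive semidefinite $n\times n$ matrix of rank at most $\xi n$ among all positive semidefinite matrices. This answers a question of Wang, Xu and Tang. For every $\xi\in(0,\frac12)$, the threshold is strictly below Gordon's bound.

## 1. Introduction

### 1.1 Previous results

Let $A$ be an $m\times N$ matrix with independent standard Gaussian entries. Many recovery guarantees assert that $\ker A$ misses a compact set $T\subset S^{N-1}$.

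Wang, Xu and Tang [1] asked when every positive semidefinite matrix of rank at most $r$ is the only positive semidefinite solution of its own measurements. They showed that this holds exactly when every nonzero matrix in the kernel has more than $r$ negative eigenvalues. They verified the condition for $m=\alpha n(n+1)/2$ and $r=\xi n$, with some $\alpha<1$ and $\xi>0$, and left the threshold open.

The best previous results known to us are these.

* **General sets.** Gordon [2] proved that $\min_T|Ax|\ge\sqrt m-w(T)-O_P(1)$, where $w(T)$ is the Gaussian width. This is sharp for convex cones [3, 4, 5], which describe the recovery of one signal. Recovery of all signals leads to nonconvex sets.
* **Matrices.** Oymak and Hassibi [6] derived explicit sufficient sampling rates for the problem of [1] from Gordon's theorem.
* **Vectors.** Sufficient rates were given by Donoho and Tanner [7] and by Stojnic [8].
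* **Exact nonconvex formulas.** Parisi-type formulas were recently proved for spherical and Ising perceptrons and orthogonally invariant Ising models [9, 10, 11], and for nonconvex vector spin glasses [12, 13]. They concern spherical or product reference measures. The Gaussian vector problem is dual to a spherical perceptron at zero temperature, so it is close to these works. They do not cover general sets or sets defined by eigenvalues.

### 1.2 The formula for an arbitrary set

Put $\alpha=m/N$ and
$$\mathcal S_\alpha(T)=\frac1N\,E\min_{x\in T}|Ax|^2 .$$
Let $W$ be a Brownian motion in $\mathbb R^N$ on $[0,1]$, with filtration $(\mathcal F_t)$. Let $\mathcal K$ be the set of continuous nondecreasing functions $\kappa:[0,1]\to(0,1]$ such that $1/\kappa$ is concave. Unmarked integrals are over $[0,1]$. Define
$$G_\alpha(T,\kappa)=\sup_X E\Big[2\sqrt{\alpha/N}\,\Big\langle X,\int\kappa\,dW\Big\rangle-\alpha\int|X-X_t|^2\,d\kappa(t)\Big].$$
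Here $X$ ranges over $\mathcal F_1$-measurable random points of $T$, and $X_t=E[X\mid\mathcal F_t]$. Set
$$\mathcal E_\alpha(T)=\sup_{\kappa\in\mathcal K}\big\{\alpha\,c(\kappa)-G_\alpha(T,\kappa)\big\},\qquad c(\kappa)=\kappa(0)+\int(\kappa-\kappa^2).\tag{1.1}$$
Restricting to constant $\kappa$ gives $(\sqrt\alpha-w(T)/\sqrt N)_+^2$, which is Gordon's bound.

**Theorem 1.** *For every $\varepsilon>0$ there are $L$ and $N_0$ such that the following hold for all $N\ge N_0$, all $1\le m\le N$ and all nonempty compact $T\subset S^{N-1}$.*

*(a) $\mathcal S_\alpha(T)\ge\mathcal E_\alpha(T)-\varepsilon$.*

*(b) $T$ is a union of at most $L$ compact sets $T_i$, independent of $m$, with $|\mathcal S_\alpha(T_i)-\mathcal E_\alpha(T_i)|\le\varepsilon$ for every $i$.*

*(c) If $T$ is an orbit of a compact subgroup of $O(N)$, then $|\mathcal S_\alpha(T)-\mathcal E_\alpha(T)|\le\varepsilon$.*

*(d) With probability at least $1-\varepsilon$,*
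$$\Big|\frac1N\min_{x\in T}|Ax|^2-\sup_{T=T_1\cup\dots\cup T_L}\ \min_i\ \mathcal E_\alpha(T_i)\Big|\le3\varepsilon,$$
*where the $T_i$ are compact. This also holds if $A$ has independent uniform $\pm1$ entries.*

### 1.3 The uniqueness thresholds

Let $\mathbb V_n$ be either the real symmetric $n\times n$ matrices or the diagonal ones (the *vector case*). Give it the Frobenius norm, and let $N=\dim\mathbb V_n$. Fix $\xi\in(0,\frac12)$.

We say that *uniqueness holds* if every $x\succeq0$ of rank at most $\xi n$ is the only $x'\succeq0$ with $Ax'=Ax$. In the *fixed-trace variant* we also require $\operatorname{tr}x'=\operatorname{tr}x$.

Let $T_n$ be the set of unit elements with at most $\xi n$ negative eigenvalues, and with trace zero in the fixed-trace variant. Uniqueness holds if and only if $\ker A\cap T_n=\emptyset$. Indeed, $x'-x$ has at most $\xi n$ negative eigenvalues, and conversely a kernel element splits into its positive and negative parts.

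For matrices, let $\gamma_s$ be the centered semicircle law of variance $s$, and let $\boxplus$ be free convolution. For vectors, use the Gaussian law and ordinary convolution. For laws on $\mathbb R$ with finite second moment, let $\mathsf d(\nu,\rho)$ and $\langle\nu,\rho\rangle$ be the $L^2$ distance and inner product of their quantile functions.

For strictly increasing $\kappa\in\mathcal K$, put $\kappa_j=\kappa(j/k)$ and
$$\mathsf G^k_\alpha(\nu,\kappa)=\sup_{\rho_1,\dots,\rho_{k-1}}\Big\{2\sqrt\alpha\,\langle\nu,\bar\rho_k\rangle-\sum_{j=1}^{k-1}\frac{\mathsf d(\rho_j,\bar\rho_j)^2}{\kappa_j-\kappa_{j-1}}\Big\}-\alpha(\kappa_{k-1}-\kappa_0),$$
where $\rho_0=\delta_0$ and $\bar\rho_{j+1}=\rho_j\boxplus\gamma_{\kappa_j^2/k}$. We will show that $\mathsf G_\alpha=\lim_k\mathsf G_\alpha^k$ exists. Define
$$\mathsf E(\alpha,\xi)=\inf_\nu\sup_\kappa\{\alpha\,c(\kappa)-\mathsf G_\alpha(\nu,\kappa)\},\qquad \alpha_*(\xi)=\inf\{\alpha\in(0,1]:\mathsf E(\alpha,\xi)>0\}.$$
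The infimum is over laws $\nu$ with second moment $1$ and $\nu((-\infty,0))\le\xi$. In the fixed-trace variant, $\nu$ must also have mean zero.

**Theorem 2.** *Let $m/N\to\alpha\in(0,1)$. For matrices and for vectors, with or without fixed trace, the following hold.*

*(i) $N^{-1}\min_{T_n}|Ax|^2\to\mathsf E(\alpha,\xi)$ in probability.*

*(ii) The probability of uniqueness tends to $1$ if $\alpha>\alpha_*(\xi)$, and to $0$ if $\alpha<\alpha_*(\xi)$.*

*(iii) $\alpha_*(\xi)<\lim_n w(T_n)^2/N$.*

*In the vector case, the same statements hold for independent uniform $\pm1$ entries.*

The fixed-trace vector problem with signs has the same kernel as the Bernoulli $0$–$1$ model of [1]. Theorem 2 therefore gives the sharp threshold for that model too. The formulas are variational, and we obtain no closed forms or rates of convergence.

### 1.4 Method

We use the control representation of the Parisi equation and the convexity it implies [14, 15]. The form of (1.1) is related to the formulas in [16, 17]. Conditional log-concavity of the Gaussian field is an idea of Aronow and Lopatto [10]. It was combined with permutation symmetry in [12, 13], and a form of Lemma 3 appears in [12].

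Two new steps remove the need for symmetry. First, every measure on the sphere splits into boundedly many pieces that are negligible or have almost $C^{1,1}$ Parisi functionals (Lemma 5). Second, adding $\delta N$ rows may destroy this regularity, but splitting again restores it at a cost of $o(\delta)$ (Theorem 9). We can therefore add all the rows, one block at a time.

## 2. The Parisi equation for an arbitrary measure

Fix $\beta\ge2$. Through Section 5, the constants $C,c>0$ depend only on $\beta$. A *measure* is a finite nonzero Borel measure $\pi$ on $S^{N-1}$, and $|\pi|$ is its mass. Put
$$\pi^A=e^{-\beta|Ax|^2/2}\pi,\qquad F_\pi(\alpha)=N^{-1}E\log|\pi^A|,$$
where $A$ has $\lfloor\alpha N\rfloor$ rows in the second formula.

For a pair $\theta=(\sigma,\mu)$ of smooth functions on $[0,1]$ with $\sigma>0$ and $\mu\ge0$, consider
$$\partial_t\Phi+\frac{N\sigma^2}{2}\big(\Delta\Phi+\mu|\nabla\Phi|^2\big)=0,\qquad\Phi(1,y)=\log\int e^{\langle x,y\rangle}\pi(dx).$$
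We use the following standard facts; see [14, 15], and [12] for several dimensions. There is a unique classical solution with bounded spatial derivatives of all positive orders. It is convex in $y$ and satisfies $|\nabla\Phi|\le1$. The quantity $\psi_\pi(\theta)=\Phi(0,0)/N$ equals
$$\sup_{u}E\Big[\frac1N\Phi\Big(1,\sqrt N\int\sigma\,dW+N\int\sigma^2\mu\,u\,dt\Big)-\frac12\int\sigma^2\mu|u|^2dt\Big],\tag{2.1}$$
where $u$ ranges over progressive processes with $|u|\le1$. These facts follow from the maximum principle, Duhamel's formula and Itô's formula, and do not require $\mu$ to be monotone.

By (2.1), $\psi_\pi$ is increasing in $\pi$. On bounded sets of parameters it is Lipschitz in $L^\infty\times L^1$, uniformly in $N$ and $\pi$. In particular, for the parameters used below,
$$\big|\psi_\pi(\theta)-N^{-1}\log|\pi|\big|\le C\|\sigma\|_\infty.\tag{2.2}$$

Let $\Theta$ be the set of smooth pairs with
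$$0<\sigma\le\beta,\quad|\sigma'|\le\beta^2,\quad\mu(0)=0,\quad\mu(1)=1,\quad\mu'>0\text{ on }[0,1].$$
For $\theta\in\Theta$, put $Y_t=\sqrt N\int_0^t\sigma\,dW$. Let $U_t,M_t,H_t$ be the value, gradient and Hessian of $\Phi(t,\cdot)$ at $Y_t$, and let $Z=\sqrt N\sigma M$. Then $dU=Z\cdot dW-\frac12\mu|Z|^2dt$.

Define a law $Q$ of $(W,x)$ by the following density with respect to Wiener measure times $\pi$:
$$\exp\Big(\int\mu\,dU+\langle x,Y_1\rangle-U_1\Big)=\exp\Big(\langle x,Y_1\rangle-\int U_t\,d\mu(t)\Big).\tag{2.3}$$
By Girsanov's theorem, $W^*=W-\int_0^\cdot\mu Z\,dt$ is an $(\mathcal F_t)$-Brownian motion under $Q$, and
$$dU=Z\cdot dW^*+\tfrac12\mu|Z|^2dt,\qquad dM=\sqrt N\sigma H\,dW^*.$$
Hence $M_t=E_Q[x\mid\mathcal F_t]$. The *profile* $q(t)=E_Q|M_t|^2$ is nondecreasing, with values in $[0,1]$.

**Lemma 3.** *Let $\Sigma_t=\operatorname{Cov}_Q(x\mid\mathcal F_t)$. Then*
$$E_Q\operatorname{tr}H_t+\mu(t)q(t)=1-\int_t^1q\,d\mu,\qquad\int\sigma^2\mu^2E_Q\|\Sigma_t\|_F^2\,dt\le\frac1N.$$

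*Proof.* The matrix quadratic variation of $M$ is $d[M]=N\sigma^2H^2dt$. Differentiating the equation twice shows that $H$ has drift $-\mu\,d[M]$ under $Q$. Since $H_1=\Sigma_1$,
$$H_t=E_Q\Big[\Sigma_1+\int_t^1\mu\,d[M]\ \Big|\ \mathcal F_t\Big].$$
Taking traces and integrating by parts gives the identity. The same expression without the factor $\mu$ equals $\Sigma_t$, so $H_t\succeq\mu(t)\Sigma_t$. Finally, $N\int\sigma^2E_Q\|H_t\|_F^2dt=q(1)-q(0)\le1$. ∎

A *perturbation* of $\theta\in\Theta$ is a smooth pair $(f,g)$ with $|f|\le\sigma/2$ and
$$\|(f,g)\|:=\|f\|_\infty+\|f'\|_\infty+\|g\|_\infty+\|g'\|_\infty\le\tfrac12 .$$
Put
$$\theta^{f,g}=\Big(\sigma+f,\frac{\mu}{1-g}\Big),\qquad\Xi=\sqrt N\Big\langle x,\int f\,dW\Big\rangle+\int g\,dU.$$
The equations for $U$ and $M$, together with Lemma 3, give
$$\frac{E_Q\Xi}N=\Lambda_q(f,g):=\int f\sigma\Big(1-\int_t^1q\,d\mu\Big)dt+\frac12\int g\mu\sigma^2q\,dt.\tag{2.4}$$

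**Lemma 4.** *Let $\tilde\pi=e^v\pi$ be a measure, with $-\infty\le v\le0$. Let $\tilde U,\tilde Z$ be the processes for $\tilde\pi$ and $(\tilde\sigma,\tilde\mu)=\theta^{f,g}$, built from the same $W$. Then $D_t=\tilde U_t-U_0-\int_0^t(1-g)\,dU$ satisfies*
$$D_0=N\big(\psi_{\tilde\pi}(\theta^{f,g})-\psi_\pi(\theta)\big),\qquad e^{D_1}=E_Q[e^{v(x)+\Xi}\mid\mathcal F_1],$$
$$dD=R\cdot dW^*-\tfrac12\tilde\mu|R|^2dt,\qquad |R|\le C\sqrt N.\tag{2.5}$$
*Consequently,*
$$E_Q[v+\Xi]\le D_0\le\tfrac12\log E_Qe^{2(v+\Xi)},\tag{2.6}$$
$$E_Q(D_1-D_0)_+^2\le CN.\tag{2.7}$$

*Proof.* The endpoint values follow from the definitions. For (2.5), take $R=\tilde Z-(1-g)Z$ and complete the square, using $\mu=(1-g)\tilde\mu$. Since $0\le\tilde\mu\le2$, the process $D$ is a supermartingale and $e^{2D}$ is a submartingale. Jensen's inequality then gives (2.6). Dropping the drift gives (2.7). ∎

For one Gaussian row $a$, (2.6) gives
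$$0\le N\big(\psi_\pi(\theta)-\psi_{\pi^a}(\theta)\big)\le\tfrac\beta2E_Q\langle a,x\rangle^2.\tag{2.8}$$
The right side has mean $\beta/2$ and bounded second moment. The same bound holds for $\log|\pi|-\log|\pi^a|$, with $\pi/|\pi|$ in place of $Q$. If $A$ has at most $N$ rows, the Efron–Stein inequality therefore gives
$$\operatorname{Var}\psi_{\pi^A}(\theta)+\operatorname{Var}\big(N^{-1}\log|\pi^A|\big)\le C/N.\tag{2.9}$$

## 3. A regularity lemma

Call $\pi$ *$\eta$-regular* if, for every $\theta\in\Theta$ and every perturbation,
$$\psi_\pi(\theta^{f,g})+\psi_\pi(\theta^{-f,-g})-2\psi_\pi(\theta)\le2\beta^2\|(f,g)\|^2+\eta.$$
Multiplying $\pi$ by a constant preserves this property.

**Lemma 5.** *For each $\eta>0$ there is $L=L(\eta,\beta)$, independent of $N$, with the following property. Every measure $\pi$ is a sum of at most $L$ restrictions to disjoint sets, each of which is $\eta$-regular or has mass at most $e^{-N/\eta}|\pi|$. Moreover, the invariant measure on an orbit of a compact subgroup of $O(N)$ is $0$-regular.*

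*Proof.* Fix $\theta$ and $(f,g)$, and put $K=\beta^2\|(f,g)\|^2$. By (2.3) and the convexity of $\Phi$, the law of $W$ given $x$ has a log-concave density with respect to Wiener measure. Integrating $\int g\,dU$ by parts shows that $\Xi$ is $\sqrt{KN}$-Lipschitz in the Cameron–Martin norm. The Bakry–Émery criterion and Herbst's argument [20] give
$$E_Q[e^{\pm2\Xi}\mid x]\le e^{2N(\pm p(x)+K)},\qquad p(x):=N^{-1}E_Q[\Xi\mid x].$$
To apply the finite-dimensional statement, approximate $W$ by polygonal paths. Both $\Xi$ and the log-density are Lipschitz in the supremum norm, so dominated convergence applies.

Write $\theta_\pm=\theta^{\pm f,\pm g}$ and $a_\pm=\psi_\pi(\theta_\pm)-\psi_\pi(\theta)-K$. Suppose that regularity fails here, so that $a_++a_->\eta$. Let
$$S_+=\{x:p(x)\le(a_+-a_-)/2\},\qquad S_-=S_+^c .$$
Apply (2.6) with $e^v=1_{S_\pm}$. Whenever the restriction is nonzero, we get
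$$\psi_{\pi|S_\pm}(\theta_\pm)\le\psi_\pi(\theta_\pm)-\tfrac12(a_++a_-)<\psi_\pi(\theta_\pm)-\tfrac\eta2.\tag{3.1}$$

For the invariant measure on an orbit, $p$ is constant on the orbit. One restriction then equals $\pi$, contradicting (3.1). This proves the last assertion.

For a general measure, note that the set of all parameters $\theta^{f,g}$ is totally bounded in $L^\infty\times L^1$. Choose a finite subset $\mathcal N$ such that moving any of these parameters to a nearest point of $\mathcal N$ changes every $\psi_\pi$ by at most $\eta/8$. This set does not depend on $N$.

By (3.1) and monotonicity in $\pi$, passing to either restriction lowers $\sum_{\theta\in\mathcal N}\psi_\pi(\theta)$ by at least $\eta/4$. Split irregular pieces repeatedly. By (2.2), a piece of generation at least $4|\mathcal N|(C+1/\eta)/\eta$ has mass at most $e^{-N/\eta}|\pi|$, and we stop there. ∎

A *model* is a sequence of measures $\pi=(\pi_N)$, indexed by infinitely many dimensions, such that $N^{-1}\log|\pi_N|$ is bounded. We always pass to a subsequence along which the functions $\psi_{\pi_N}$ and $F_{\pi_N}$ converge. This is possible by the Lipschitz bounds above. We denote the limits by $\psi_\pi$ and $F_\pi$. A model is *regular* if $\pi_N$ is $\eta_N$-regular with $\eta_N\to0$.

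A *profile* of a model at $\theta\in\Theta$ is a subsequential pointwise limit $q$ of the profiles of $\pi_N$. For a regular model,
$$0\le\psi_\pi(\theta^{f,g})-\psi_\pi(\theta)-\Lambda_q(f,g)\le2\beta^2\|(f,g)\|^2.\tag{3.2}$$
The lower bound follows from (2.4) and (2.6). The upper bound follows from regularity and the lower bound for $(-f,-g)$.

**Corollary 6.** *Let $\pi$ be a model. For each $\theta\in\Theta$ there is a regular model $\pi'\le\pi$ with $\psi_{\pi'}(\theta)=\psi_\pi(\theta)$. For each $\alpha$ there is a regular model $\pi''\le\pi$ with $F_{\pi''}(\alpha)=F_\pi(\alpha)$.*

*Proof.* Apply Lemma 5 with $\eta_N\to0$ so slowly that $L\le\sqrt N$. For each piece $S_i$, Lemma 4 with $f=g=0$ gives a process $D^i$ with $D^i_1=\log Q(x\in S_i\mid\mathcal F_1)$. Thus $\max_iD_1^i\ge-\log L$, and (2.7) gives
$$\max_iD_0^i\ge-\log L-C\sqrt{LN}=-o(N).$$
Similarly, $\log|\pi_N^A|\le\log L+\max_i\log|(\pi_N|S_i)^A|$. By (2.9), some piece has the same value of $F$ as $\pi_N$, up to $o(1)$.

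Both $\psi$ and $F$ are within a constant of the normalized logarithm of the mass. The selected pieces therefore cannot have mass at most $e^{-N/\eta_N}|\pi_N|$, so they are $\eta_N$-regular. ∎

## 4. Adding rows

For a function $z:[0,1]\to[0,1]$, set
$$k_z(s)=\frac{\beta}{1+\beta\int_s^1z},\qquad u_z(s,y)=-\frac12k_z(s)y^2-\frac12\int_s^1k_z.$$
Then $u_z(1,y)=-\beta y^2/2$, and $\partial_su_z+\frac12(\partial_y^2u_z+z(\partial_yu_z)^2)=0$.

For nondecreasing $q:[0,1]\to[0,1]$, define
$$V(\mu,q)=u_z(0,0),\qquad\text{where } z(s)=\int1_{\{q(t)\le s\}}\,d\mu(t).$$
This is Lipschitz in $z\in L^1$. It is therefore Lipschitz in $\mu\in L^\infty$, and in $q\in L^1(d\mu)$.

In this section, $\Theta_0\subset\Theta$ is a fixed set that is compact in $C^1$.

**Lemma 7 (one row).** *For every $\varepsilon>0$ there is $\eta>0$ with the following property. Suppose that $N\ge1/\eta$, $\theta\in\Theta_0$, and $q:[0,1]\to[0,1]$ is nondecreasing. If $E_Q\int\big||M_t|^2-q(t)\big|dt\le\eta$, then*
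$$\big|N\,E_a\big(\psi_{\pi^a}(\theta)-\psi_\pi(\theta)\big)-V(\mu,q)\big|\le\varepsilon.$$

*Proof.* Otherwise take counterexamples with $\eta\to0$. Along a subsequence, the parameters converge in $C^1$ and the functions $q$ converge pointwise. Denote the limits by $(\sigma,\mu)$ and $q$. By Lemma 3, along a further subsequence and for almost every $t$,
$$|M_t|^2\to q(t),\qquad\|\Sigma_t\|_F\to0\qquad\text{in probability}.$$
Choose such times $0<t_1<\dots<t_k<1$. Put $q_j=q(t_j)$, $\mu_j=\mu(t_j)$ and $x_j=M_{t_j}$. Also put $q_0=\mu_0=0$, $q_{k+1}=\mu_{k+1}=1$ and $x_{k+1}=x$.

For $1\le j\le k$, the increment $I=x_{j+1}-x_j$ is centered given $\mathcal F_{t_j}$, with conditional covariance at most $\Sigma_{t_j}$. Let $I'$ be a conditionally independent copy. Then $\langle I,x_j\rangle$ and $\langle I,I'\rangle$ tend to zero in probability, and so $|I|^2\to q_{j+1}-q_j$. Expanding the square and integrating over $a$ first, as in [18], gives for each real $s$
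$$E_Q[e^{is\langle a,I\rangle}\mid\mathcal F_{t_j}]\longrightarrow e^{-s^2(q_{j+1}-q_j)/2}\quad\text{in }L^2,\text{ jointly in $a$ and $W$}.\tag{4.1}$$

Use Lemma 4 with $f=g=0$ and $v=-\beta\langle a,x\rangle^2/2$. Then $E_Q[v\mid\mathcal F_t]\le D_t\le0$. For $s<t$ and a constant $\chi>0$, (2.5) gives
$$D_s\le\chi^{-1}\log E_Q[e^{\chi D_t}\mid\mathcal F_s]\quad\text{if }\mu\le\chi\text{ on }[s,t],\tag{4.2}$$
and the reverse inequality if $\mu\ge\chi$ there. On the last interval we may replace $D_1$ by $v$. This is exact for $\chi=1$, and gives a lower bound for $\chi\le1$ by Jensen's inequality.

Let $z^-=\mu_j$ and $z^+=\mu_{j+1}$ on $(q_j,q_{j+1})$. On an interval where $z^\pm$ equals a constant $\chi>0$, the function $e^{\chi u_{z^\pm}}$ solves the backward heat equation. It has an integrable Fourier transform in $y$, and all exponentials involved are at most one. Backward induction using (4.1) and (4.2) therefore gives
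$$u_{z^-}(q_1,\langle a,x_1\rangle)-o_P(1)\le D_{t_1}\le u_{z^+}(q_1,\langle a,x_1\rangle)+o_P(1).$$

On the first interval, the supermartingale property, (4.2) and Jensen's inequality give
$$E_aE_QD_{t_1}\le E_aD_0\le\mu_1^{-1}\log E_aE_Qe^{\mu_1D_{t_1}}+o(1).$$
The variable $\langle a,x_1\rangle$ converges in law to $N(0,q_1)$, and $D_{t_1}$ is bounded in $L^2$. Hence all limit points of $E_aD_0$ lie between $u_{z^-}(0,0)$ and $u_{z^+}(0,0)$.

The function $z$ defining $V(\mu,q)$ satisfies $z^-\le z\le z^+$ almost everywhere. Refining the partition makes $z^+-z^-$ uniformly small. Thus $E_aD_0\to V(\mu,q)$, a contradiction. ∎

**Lemma 8 (a block of rows).** *There is a nondecreasing function $\omega$, depending only on $\beta$ and $\Theta_0$, with $\omega(0+)=0$ and the following property. Let $\pi$ be a regular model with profile $q$ at $\theta_*=(\sigma_*,\mu_*)\in\Theta_0$, and let $0<\delta\le\alpha\le1$. Then there is a model $\pi'$ such that $F_{\pi'}(\alpha-\delta)=F_\pi(\alpha)$ and, for all $\theta\in\Theta_0$,*
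$$|\psi_{\pi'}(\theta)-\psi_\pi(\theta)-\delta V(\mu_*,q)|\le\delta\,\omega(\delta+\|\theta-\theta_*\|_\infty).$$

*Proof.* Put $r=\delta+\|\theta-\theta_*\|_\infty$. By (2.8), only small $r$ matters. Let $B$ be Gaussian with at most $\delta N+1$ rows. Let $Q$ and $M$ refer to $(\pi_N^B,\theta)$, and write $E=E_BE_Q$.

Apply (2.7) with $f=v=0$. Here $D_1/N$ equals $\frac12\int g\mu\sigma^2|M_t|^2dt$, up to an error of order $N^{-1/2}$ in $L^2$. By monotonicity,
$$D_0/N\le\big[\psi_{\pi_N}(\theta^{0,g})-\psi_{\pi_N}(\theta)\big]+\big[\psi_{\pi_N}(\theta)-\psi_{\pi_N^B}(\theta)\big].$$
By (2.8), the second bracket is nonnegative with mean at most $\beta\delta/2+o(1)$. Replace $\theta$ by $\theta_*$ at a cost of $Cr$, and use (3.2). This gives
$$E\Big(\int g\mu_*\sigma_*^2\,(|M_t|^2-q(t))\,dt\Big)_+\le C\big(r+\|(0,g)\|^2\big)+o(1).$$

Let $\phi$ be a smooth probability density supported in $(0,h)$. For $t\in[h,1-h]$, choose $g=\pm\sqrt r\,\phi(\cdot-t)/(\mu_*\sigma_*^2)$. For small $r$ we obtain
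$$E\Big|\int\phi(s-t)\,(|M_s|^2-q(s))\,ds\Big|\le C_{h,\Theta_0}\sqrt r+o(1).$$
Since $|M|^2$ is a submartingale, the variable
$$E_Q\Big[\int\phi(s-t)|M_s|^2ds\ \Big|\ \mathcal F_t\Big]-|M_t|^2$$
is nonnegative. Its mean is at most $E|M_{t+h}|^2-E|M_t|^2$, whose integral in $t$ is at most $h$. Smoothing $q$ costs another $h$, and the two end intervals cost $2h$. Therefore
$$E\int\big||M_t|^2-q(t)\big|\,dt\le4h+C_{h,\Theta_0}\sqrt r+o(1),$$
uniformly in the number of rows of $B$.

Now apply Lemma 7 to each successive row, conditionally on the preceding rows. Markov's inequality bounds the probability that its hypothesis fails, and (2.8) bounds the increment in that event. Summing over the rows proves the desired estimate with $E\psi_{\pi_N^B}(\theta)$ in place of $\psi_{\pi'}(\theta)$, up to $o(1)$, when $B$ has $\lfloor\alpha N\rfloor-\lfloor(\alpha-\delta)N\rfloor$ rows.

For this $B$ we also have $EF_{\pi_N^B}(\alpha-\delta)=F_{\pi_N}(\alpha)$. By (2.9) and equicontinuity on $\Theta_0$, we can choose realizations $B_N$ for which all these quantities, and $N^{-1}\log|\pi_N^{B}|$, are within $o(1)$ of their means. Take $\pi'_N=\pi_N^{B_N}$. ∎

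## 5. The free energy of a regular model

Let $\mathcal K_\beta\subset\mathcal K$ consist of the functions
$$\kappa(t)=\Big(1+\beta\int_t^1\mu\Big)^{-1},\qquad\mu:[0,1]\to[0,1]\text{ nondecreasing}.$$
Thus $\kappa(1)=1$ and $\kappa'=\beta\mu\kappa^2$. Put $\theta(\alpha,\kappa)=(\beta\sqrt\alpha\,\kappa,\mu)$ and
$$P_\pi(\alpha,\kappa)=\psi_\pi(\theta(\alpha,\kappa))-\frac{\alpha\beta}2\Big(1+\int(\kappa-\kappa^2)\Big).$$
For nonsmooth or degenerate parameters, define $\psi$ by (2.1). That formula now reads
$$\psi_\pi(\theta(\alpha,\kappa))=\sup_uE\Big[\frac1N\Phi\Big(1,\beta\sqrt{\alpha N}\int\kappa\,dW+N\alpha\beta\int u\,d\kappa\Big)-\frac{\alpha\beta}2\int|u|^2d\kappa\Big].\tag{5.1}$$
The right side is convex in $\kappa$. Hence
$$\kappa\longmapsto P_\pi(\alpha,\kappa)-\tfrac{\alpha\beta}2\|\kappa\|_2^2\quad\text{is convex}.\tag{5.2}$$

**Theorem 9.** *Every regular model satisfies $F_\pi(\alpha)=\inf_{\kappa\in\mathcal K_\beta}P_\pi(\alpha,\kappa)$ for all $\alpha\in[0,1]$.*

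*Proof.* **Step 1: a finite-dimensional set of parameters.** Let $\mathcal K^\circ$ be the set of $\kappa\in\mathcal K_\beta$ for which $\mu$ is smooth, with $\mu(0)=0$, $\mu(1)=1$ and $\mu'>0$. Equivalently, $\kappa$ is smooth and positive, and
$$\kappa(1)=1,\quad\kappa'(0)=0,\quad\kappa'(1)=\beta,\quad\kappa''>2(\kappa')^2/\kappa.$$
So $\mathcal K^\circ$ is convex. It is dense in $\mathcal K_\beta$, which is compact for the distance $\|\kappa'-\tilde\kappa'\|_1$.

Fix $\varepsilon\in(0,1)$. Let $\mathcal C\subset\mathcal K^\circ$ be the convex hull of a finite $\varepsilon$-net of $\mathcal K_\beta$. Let $\mathcal C^+\subset\mathcal K^\circ$ be a compact neighborhood of $\mathcal C$ in its affine hull. Set
$$\Theta_0=\{\theta(\alpha,\kappa):\varepsilon/2\le\alpha\le1,\ \kappa\in\mathcal C^+\},\qquad\operatorname{val}_\pi(\alpha)=\min_{\kappa\in\mathcal C}P_\pi(\alpha,\kappa).$$
Then $\operatorname{val}_\pi$ is within $C\varepsilon$ of the infimum in the theorem. Below, $K$ may depend on $\varepsilon$ and $\mathcal C^+$, but $C$ and $c$ do not.

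**Step 2: first derivatives.** Fix a regular model $\pi$, a number $\alpha\in[\varepsilon,1]$, and a minimizer $\kappa\in\mathcal C$. Let $q$ be a profile at $\theta(\alpha,\kappa)=(\sigma,\mu)$. Put
$$b(t)=q(t)-t,\qquad J(t)=\int_t^1b\,d\mu.$$
Let $\delta\ge0$ be small, and let $h$ be small and parallel to the affine hull of $\mathcal C$. Write $\|h\|=\|h\|_2$; all norms on this finite-dimensional space are equivalent.

The function $\mu(t)/t$ is smooth and positive on $[0,1]$. Hence $\theta(\alpha-\delta,\kappa+h)=\theta(\alpha,\kappa)^{f,g}$ with $\|(f,g)\|\le K(\delta+\|h\|)$. To first order,
$$f=\beta\sqrt\alpha\,h-\frac{\delta\sigma}{2\alpha},\qquad g\mu=\frac{h'}{\beta\kappa^2}-\frac{2\mu h}{\kappa}.$$
Substitute these into (3.2), using $h(1)=0$ and
$$1-\int_t^1q\,d\mu=\frac{1-\kappa}{\beta\kappa}+t\mu-J.$$
After an integration by parts, we find
$$\big|P_\pi(\alpha-\delta,\kappa+h)-P_\pi(\alpha,\kappa)-\ell(h)+\delta p\big|\le K(\delta^2+\|h\|^2),\tag{5.3}$$
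where
$$\ell(h)=\alpha\beta\Big[\frac12\int bh'-\beta\int\kappa h\,(J+\mu b)\Big],\qquad p=-\frac\beta2\int\kappa-\frac{\beta^2}2\int\kappa^2J.$$

**Step 3: approximate stationarity.** The function $b$ has total variation at most $2$. Thus $|\ell(h)|\le C\alpha\|h\|_\infty$ for every Lipschitz $h$. Minimality gives $\ell(\tilde\kappa-\kappa)\ge0$ for $\tilde\kappa\in\mathcal C$, and therefore
$$\ell(\tilde\kappa-\kappa)\ge-C\alpha\varepsilon\qquad(\tilde\kappa\in\mathcal K_\beta).\tag{5.4}$$

For $s\in[0,1]$, let $\mu_s$ be the distribution function of the image of $d\mu$ under $t\mapsto t+sb(t)\in[0,1]$. Let $\kappa_s\in\mathcal K_\beta$ correspond to $\mu_s$. In the supremum norm,
$$\kappa_s-\kappa=h_s+O(s^2),\qquad h_s(t)=-\beta\kappa(t)^2\int_t^1(\mu_s-\mu).$$
We have $h_s'=\beta\kappa^2(\mu_s-\mu)+2\beta\mu\kappa h_s$. With $\Gamma(t)=\frac12\kappa(t)^2b(t)+\beta\int_0^t\kappa^3J$, it follows that
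$$\frac{\ell(h_s)}{\alpha\beta^2}=\int(\mu_s-\mu)\Gamma=-\int\Big(\int_t^{t+sb(t)}\Gamma\Big)d\mu(t)\le-s\int b\Gamma\,d\mu+Cs^2.$$
The inequality holds because $\Gamma(t)+Ct$ is nondecreasing. By Fubini's theorem,
$$\int b\Gamma\,d\mu=\frac12\int\kappa^2b^2\,d\mu+\beta\int\kappa^3J^2\,dt\ge c\int b^2d\mu.$$
Taking $s=\sqrt\varepsilon$ and using (5.4) gives $\int b^2d\mu\le C\sqrt\varepsilon$.

If $q(t)=t$, both $V(\mu,q)$ and $p$ equal $-\frac\beta2\int\kappa$. Both are Lipschitz in $q\in L^1(d\mu)$, so
$$|V(\mu,q)-p|\le C\varepsilon^{1/4}.\tag{5.5}$$

**Step 4: adding a block and restoring regularity.** Let $\delta\le\varepsilon/2$ be small, and let $\pi'$ be given by Lemma 8 with $\theta_*=\theta(\alpha,\kappa)$. Put $p_0=\operatorname{val}_\pi(\alpha)+\delta(V(\mu,q)-p)$. By (5.3), for $\|h\|\le\sqrt\delta$,
$$|P_{\pi'}(\alpha-\delta,\kappa+h)-p_0-\ell(h)|\le K\|h\|^2+\tau,\tag{5.6}$$
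where $\tau=K\delta^2+\delta\,\omega(K\sqrt\delta)$. Thus $\tau=o(\delta)$, uniformly in $\pi$ and $\alpha$. In particular,
$$\operatorname{val}_{\pi'}(\alpha-\delta)\le p_0+\tau.\tag{5.7}$$

By Corollary 6, there is a regular model $\pi''\le\pi'$ such that $\varphi=P_{\pi''}(\alpha-\delta,\cdot)$ lies below $P_{\pi'}(\alpha-\delta,\cdot)$, with equality at $\kappa$.

Let $\kappa+h\in\mathcal C$ with $h\ne0$, and put $s=\sqrt\tau/\|h\|$. We may assume that $\tau\le\delta$. Use (5.2) at the three points $\kappa-sh$, $\kappa$ and $\kappa+h$, and use (5.6) at the first two. This gives
$$\varphi(\kappa+h)-\varphi(\kappa)\ge\frac{\varphi(\kappa)-\varphi(\kappa-sh)}s+\frac\varepsilon2\|h\|^2\ge\ell(h)-(K+2)\sqrt\tau\,\|h\|+\frac\varepsilon2\|h\|^2.$$
Since $\ell(h)\ge0$, we conclude that
$$\operatorname{val}_{\pi''}(\alpha-\delta)\ge p_0-\tau-\frac{(K+2)^2}{2\varepsilon}\,\tau=p_0-o(\delta).\tag{5.8}$$

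**Step 5: iteration.** Let $\operatorname{err}(\alpha)$ be the supremum of $|F_\pi(\alpha)-\operatorname{val}_\pi(\alpha)|$ over regular models. Fix $\delta$ so small that the $o(\delta)$ terms in (5.7) and (5.8) are at most $\varepsilon^{1/4}\delta$.

Corollary 6 also gives a regular model $\pi'''\le\pi'$ such that
$$F_{\pi''}(\alpha-\delta)\le F_{\pi'}(\alpha-\delta)=F_\pi(\alpha)=F_{\pi'''}(\alpha-\delta).$$
Apply (5.8) on the left. On the right, apply (5.7) and $\operatorname{val}_{\pi'''}\le\operatorname{val}_{\pi'}$. Together with (5.5), these give
$$\operatorname{err}(\alpha)\le\operatorname{err}(\alpha-\delta)+C\varepsilon^{1/4}\delta\qquad(\alpha\ge\varepsilon).$$
For $\alpha\le\varepsilon$, (2.2) and the one-row bound give $\operatorname{err}(\alpha)\le C\sqrt\varepsilon$. Hence $\operatorname{err}\le C\varepsilon^{1/4}$ everywhere. Let $\varepsilon\to0$. ∎

## 6. Proof of Theorem 1

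From now on $C$ does not depend on $\beta$.

**Reduction to $\mathcal K_\beta$.** For a random unit vector $X$, the function $q_X(t)=E|X_t|^2$ is the distribution function of a probability measure on $[0,1]$, and
$$\kappa(0)+\int E|X-X_t|^2d\kappa=\int_{[0,1]}\kappa\,dq_X.\tag{6.1}$$
It follows that, for all nondecreasing $\kappa$ and $\tilde\kappa$,
$$|G_\alpha(T,\kappa)-G_\alpha(T,\tilde\kappa)|\le4\|\kappa-\tilde\kappa\|_\infty.\tag{6.2}$$
Given $\kappa\in\mathcal K$, the function $\max\{\kappa,(1+\beta(1-t))^{-1}\}$ belongs to $\mathcal K_\beta$. It is within $\beta^{-1/2}$ of $\kappa$ in $L^2$, and this replacement can only increase (6.1). So restricting (1.1) to $\mathcal K_\beta$ changes $\mathcal E_\alpha(T)$ by at most $C\beta^{-1/2}$.

**Zero temperature.** Call a probability measure $\pi$ on $T$ *spread* if every closed ball of radius $1/\beta$ centered in $T$ has mass at least $(3\beta)^{-N}$. For such a measure,
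$$0\le\max_{x\in T}\langle x,y\rangle-\Phi(1,y)\le|y|/\beta+N\log(3\beta).$$
Insert this in (5.1). Write $2\langle X,u\rangle-|u|^2=1-|X-u|^2$, and note that $u_t=X_t$ is optimal for a given $X$. We obtain
$$\tfrac2\beta\,\psi_\pi(\theta(\alpha,\kappa))=G_\alpha(T,\kappa)+\alpha(1-\kappa(0))+O(\beta^{-1}\log(3\beta)).$$
On a ball of radius $1/\beta$, the value of $|Ax|^2$ differs from its value at the center by at most $2\|A\|^2/\beta$. Since $E\|A\|^2\le CN$, we conclude that
$$\Big|\mathcal E_\alpha(T)+\frac2\beta\inf_{\mathcal K_\beta}P_\pi(\alpha,\cdot)\Big|+\Big|\mathcal S_\alpha(T)+\frac2\beta F_\pi(\alpha)\Big|\le C\beta^{-1/2}.$$

There are $\eta>0$ and $N_0$, depending on $\beta$, such that every $\eta$-regular probability measure in dimension $N\ge N_0$ satisfies $|F_\pi(\alpha)-\inf P_\pi(\alpha,\cdot)|\le1$ for all $\alpha$. Otherwise, by equicontinuity in $(\alpha,\kappa)$, a sequence of counterexamples would give a model contradicting Theorem 9. Therefore
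$$|\mathcal S_\alpha(T)-\mathcal E_\alpha(T)|\le C\beta^{-1/2}\quad\text{if $T$ carries a spread, $\eta$-regular measure.}\tag{6.3}$$

**Parts (b) and (c).** Every $T$ has a $1/\beta$-net with at most $(3\beta)^N$ points. The invariant probability measure on an orbit is therefore spread. Lemma 5 and (6.3) prove (c).

For (b), apply Lemma 5 to the uniform measure on such a net, taking $\eta<1/\log(3\beta)$. Every nonempty piece is then $\eta$-regular, and its uniform measure is spread. Let $T_i$ consist of the points of $T$ within $1/\beta$ of the $i$-th piece. Both $\mathcal S_\alpha$ and $\mathcal E_\alpha$ are $C$-Lipschitz in the Hausdorff distance. Taking $\beta$ large proves (b).

**Parts (a) and (d).** The function $\min_T|Ax|$ is $1$-Lipschitz in $A$. By Gaussian concentration, $N^{-1}\min_T|Ax|^2$ deviates from its mean by a fixed amount with probability exponentially small in $N$. Consequently,
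$$\mathcal S_\alpha\Big(\bigcup_iT_i\Big)=\min_i\mathcal S_\alpha(T_i)+o(1)\quad\text{for any family of }e^{o(N)}\text{ sets}.\tag{6.4}$$
Since $\mathcal E_\alpha(T_i)\ge\mathcal E_\alpha(T)$, part (b) with $\varepsilon/2$ in place of $\varepsilon$ implies (a). Parts (a), (b) and (6.4) imply the Gaussian case of (d).

**Signs.** Let $A'$ have independent uniform signs. We show that $N^{-1}\min_T|A'x|^2-\mathcal S_\alpha(T)\to0$ in probability, uniformly in $T$ and $m$. We separate the large coordinates, as in [19].

Both quantities have mean at most $\alpha$, so we may assume that $\alpha$ is bounded below. Since $\|A'\|=O_P(\sqrt N)$, we may also replace $T$ by a fine net of size $e^{O(N)}$. Split this net into $e^{o(N)}$ classes according to the set $I=\{j:|x_j|>N^{-1/4}\}$, which has at most $\sqrt N$ elements.

Let $\pi$ be counting measure on one class. By the bound following (2.8), the row martingale differences of $\log|\pi^{A'}|$ are conditionally subexponential. Bernstein's inequality gives concentration for all classes simultaneously. It therefore suffices to show, for fixed $\beta$, that $E\log|\pi^{A'}|=E\log|\pi^A|+o(N)$, and then to let $\beta\to\infty$.

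Replace the entries outside the columns $I$ by Gaussians, one row $a$ at a time. Given the other rows, the relevant quantity is $E\log\int e^{-\beta\langle a,x\rangle^2/2}d\pi_0$, for a probability measure $\pi_0$ on the class. The integral lies in $[0,1]$, and its logarithm is bounded in $L^2$. By Lindeberg's replacement argument, its $k$-th moment changes by $O_{k,\beta}(N^{-1/4})$. Polynomial approximation shows that each row contributes $o(1)$, uniformly.

Finally, the singular values of an $m\times|I|$ sign or Gaussian matrix are $\sqrt m+o(\sqrt N)$, with error in $L^2$. Two such matrices thus agree up to $o(\sqrt N)$ in operator norm after an orthogonal transformation of $\mathbb R^m$. That transformation preserves the law of the other, Gaussian, columns. Replacing the columns in $I$ therefore costs $o(N)$. ∎

## 7. Proof of Theorem 2

For $x\in\mathbb V_n$, let $\rho_x$ be the empirical eigenvalue distribution of $\sqrt n\,x$. Let $O(x)$ be its orbit under orthogonal conjugation, or under permutations in the vector case. By the Hoffman–Wielandt inequality,
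$$\operatorname{dist}(y,O(x))=\mathsf d(\rho_x,\rho_y),\qquad\max_{x'\in O(x)}\langle x',y\rangle=\langle\rho_x,\rho_y\rangle.\tag{7.1}$$
For a standard Gaussian $g\in\mathbb V_n$ and fixed $s,R$,
$$\sup_{|y|\le R}E\,\mathsf d\big(\rho_{y+\sqrt{s/N}\,g},\ \rho_y\boxplus\gamma_s\big)^2\to0.\tag{7.2}$$
To see this, take a subsequence along which $\rho_y$ converges weakly to some $\rho$. Both laws in (7.2) then converge weakly to $\rho\boxplus\gamma_s$, by Pastur's theorem [21] or the law of large numbers. Their quantile functions are at bounded $L^4$ distance from that of $\rho_y$, by Weyl's inequality or the obvious coupling. This gives convergence in $L^2$.

### 7.1 The limit

Fix a strictly increasing $\kappa\in\mathcal K$. Let $\kappa^{(k)}$ equal $\kappa_j$ on $[j/k,(j+1)/k)$, with no jump at $1$, and put $d_j=\kappa_j-\kappa_{j-1}$. Given $\mathcal F_{j/k}$-measurable controls $z_j$, define
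$$y_0=z_0=0,\qquad y_{j+1}=y_j+z_j+\kappa_jN^{-1/2}\big(W_{(j+1)/k}-W_{j/k}\big).$$
For a unit element $x$, completing the square and using (7.1) gives
$$G_\alpha(O(x),\kappa^{(k)})=\sup_zE\Big[2\sqrt\alpha\,\langle\rho_x,\rho_{y_k}\rangle-\sum_{j=1}^{k-1}\frac{|z_j|^2}{d_j}\Big]-\alpha(\kappa_{k-1}-\kappa_0).$$
For a given $X$, the optimal control is $z_j=\sqrt\alpha\,d_jX_{j/k}$, which is bounded.

For an upper bound, take $\rho_j=\rho_{y_j+z_j}$ pathwise in the definition of $\mathsf G^k$. By (7.2), $E\,\mathsf d(\rho_{y_j},\bar\rho_j)^2\to0$. Hence, uniformly in $x$ and $\nu$,
$$G_\alpha(O(x),\kappa^{(k)})\le\mathsf G^k_\alpha(\nu,\kappa)+C\,\mathsf d(\rho_x,\nu)+o(1).\tag{7.3}$$
For a lower bound, fix $\rho_1,\dots,\rho_{k-1}$. Let $z_j$ move $y_j$ to a nearest point of a fixed orbit whose spectral law approximates $\rho_j$. Then (7.1) and (7.2) give the matching lower bound whenever $\mathsf d(\rho_{x_n},\nu)\to0$.

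Every law $\nu$ with second moment $1$ is such a limit of unit elements $x_n$. By (6.2), the limit $\mathsf G_\alpha$ therefore exists, uniformly in $\nu$, and $G_\alpha(O(x_n),\kappa)\to\mathsf G_\alpha(\nu,\kappa)$.

By the reduction to $\mathcal K_\beta$ and (6.2), finitely many strictly increasing $\kappa$ compute (1.1) to any given accuracy, for all $N$ and $T$ at once. Write $\mathsf e(\nu)=\sup_\kappa\{\alpha c(\kappa)-\mathsf G_\alpha(\nu,\kappa)\}$. It follows that
$$\mathcal E_\alpha(O(x_n))\to\mathsf e(\nu),\qquad\mathcal E_\alpha(O(x))\ge\mathsf e(\rho_x)-o(1)\ \text{ uniformly over unit }x.\tag{7.4}$$

Each $\rho_x$ with $x\in T_n$ is admissible in the definition of $\mathsf E$. Conversely, each admissible $\nu$ is a limit of such laws. To see this, average its quantile function over $n$ equal intervals. If there is one negative value too many, add the negative value nearest zero to its negative neighbor and replace it by zero. Then normalize.

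Rounding the eigenvalues of $\sqrt n\,x$ to multiples of $\varepsilon$ gives at most $(n+1)^{2\sqrt n/\varepsilon+3}=e^{o(N)}$ multisets. So $T_n$ is within distance $\varepsilon$ of a union of $e^{o(N)}$ of its orbits. Theorem 1(c), (6.4) and (7.4) now prove (i). The comparison in Section 6 extends it to signs.

The function $\mathsf E(\cdot,\xi)$ is nonnegative and nondecreasing by (i). It is continuous because $\mathcal E_\alpha$ is uniformly Lipschitz in $\sqrt\alpha$.

### 7.2 The threshold

If $\alpha>\alpha_*$, part (i) gives uniqueness. If $\alpha<\alpha_*$, it gives only points of $T_n$ close to the kernel. We obtain an exact intersection by shifting the eigenvalues away from zero.

Choose $\alpha_1\in(\alpha,\alpha_*)$. Let $n'=\lfloor(1-\delta)n\rfloor$ and $N'=\dim\mathbb V_{n'}$. Fix $\delta>0$ and $\chi<1$ such that $\alpha_2:=\chi^2\alpha_1N'/N\ge m/N$ for large $n$. Since $\mathsf E(\alpha_1,\xi)=0$, there are orbits $O\subset T_{n'}$ with $\mathcal E_{\alpha_1}(O)\to0$. Embed them in $\mathbb V_n$ by adding zero rows and columns.

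Let $l=\lfloor\xi\delta n/2\rfloor$. Let $D$ be diagonal and supported on the last $n-n'$ coordinates. Give it $l$ entries equal to $-\varepsilon n/l$, two entries $\pm y$, and zeros elsewhere. Put
$$v=n^{-1/2}(\varepsilon I+D),\qquad O'=\chi O+v.$$
Then $v$ is traceless, and $O'$ is an orbit of the subgroup acting on the first $n'$ coordinates. For small fixed $\varepsilon>0$ and $y=0$, the elements of $O'$ have norm less than $1$. Choose $y$ so that this norm is $1$.

Replace $X$ by $\chi X+v$, and multiply the number of rows by $\chi^2$. In the unnormalized form of (1.1), the term containing $c(\kappa)$ and the correlation term are multiplied by $\chi^2$. The nonnegative term containing $|X-X_t|^2$ is multiplied by $\chi^4\le\chi^2$. Hence
$$N\,\mathcal E_{\alpha_2}(O')\le\chi^2N'\,\mathcal E_{\alpha_1}(O)=o(N).$$
By Theorem 1(c), with probability tending to one there is $x'\in O'$ with $|Ax'|=o(\sqrt N)$.

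Since $\alpha<1$, the $m$-th singular value of $A$ is at least $c_\alpha\sqrt N$ with probability tending to one [22]. For Gaussian $A$, the same holds on the traceless hyperplane. For signs with fixed trace, append the all-ones row; random column sign changes turn the result into an independent sign matrix. In every case there is $z\in\ker A$ with $|z-x'|=o(1)$, and $z$ is traceless when required.

All but at most $\xi n'+l+1\le\xi(1-\delta/2)n+1$ eigenvalues of $\sqrt n\,x'$ are at least $\varepsilon$. By (7.1), $z$ has at most $\xi(1-\delta/2)n+o(n)$ negative eigenvalues. Thus $z/|z|\in T_n\cap\ker A$, which proves (ii).

### 7.3 Gordon's bound is not sharp

Let $s_\xi<0$ be the $\xi$-quantile of $\gamma_1$. Let $\mathcal H\subset L^2(\gamma_1)$ be the closed convex cone of functions that are nonnegative on $(s_\xi,\infty)$, and have mean zero in the fixed-trace variant. Let $\Pi$ be the projection onto $\mathcal H$. Then
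$$(\Pi\,\mathrm{id})(y)=(y-\lambda)1_{\{y\notin(s_\xi,\lambda)\}}=:w f(y),\qquad\|f\|=1,\quad0<w<1.$$
Here $\lambda=0$ without the trace constraint; with it, $\lambda>0$ is chosen to make the mean zero. The function $f$ is nondecreasing and jumps at $s_\xi$.

Put $Y=W_1/\sqrt N$ and $\phi[Y]=n^{-1/2}\phi(\sqrt n\,Y)$. For increasing Lipschitz $\phi$, (7.1) and (7.2) give
$$\limsup_nE\max_{x\in T_n}\langle x,\phi[Y]\rangle\le\|\Pi\phi\|.\tag{7.5}$$
For $\phi=\mathrm{id}$ the bound is attained, since the law of $f$ is admissible. Thus $w(T_n)^2/N\to w^2$.

Suppose that $\mathsf E(w^2,\xi)=0$. By (i) and Theorem 1(a), $\limsup\mathcal E_{w^2}(T_n)\le0$. Fix $h\in(0,1)$, and put
$$\kappa(t)=\big(1+s\min(1-t,h)\big)^{-1},\qquad\bar\kappa=\int\kappa.$$
All limits below are taken as $n\to\infty$ and then $s\downarrow0$. Write $N^{-1/2}\int\kappa\,dW=\bar\kappa Y+Y'$, where $Y'$ is centered and independent of $Y$, with $E|Y'|^2\le s^2$. Testing (1.1) with $s^2\kappa$ gives random points $X\in T_n$ such that
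$$2w\,E\langle X,\bar\kappa Y+Y'\rangle-w^2\int E|X-X_t|^2d\kappa\ge w^2(\kappa(0)+\bar\kappa)-o(s).\tag{7.6}$$
In particular, $E\langle X,Y\rangle\ge w-O(s)$.

For a Lipschitz function $\phi$, apply (7.5) to $\mathrm{id}-\sqrt s\,\phi$. The function $\frac12\|\Pi(\cdot)\|^2$ has Lipschitz gradient $\Pi$, so
$$\|\Pi(\mathrm{id}-\sqrt s\,\phi)\|=w-\sqrt s\,\langle f,\phi\rangle+O_\phi(s).$$
Hence $E\langle X,\phi[Y]\rangle\ge\langle f,\phi\rangle-o(1)$. Taking $\phi$ close to $f$ shows that $E|X-f[Y]|^2\to0$. It follows that $E\langle X,Y'\rangle=o(s)$. Now (7.5) and (7.6) give
$$\int E|X-X_t|^2d\kappa\le\bar\kappa-\kappa(0)+o(s)=\int(1-t)\,d\kappa+o(s).\tag{7.7}$$

Let $f_j$ be the coefficients of $f$ in the orthonormal polynomials of $\gamma_1$, which are Chebyshev or Hermite polynomials. By Mehler's formula, and asymptotic freeness in the matrix case [23],
$$E\big|E[f[Y]\mid\mathcal F_t]\big|^2\to\sum_jf_j^2t^j.$$
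Dividing (7.7) by $s$ and passing to the limit gives
$$\int_{1-h}^1\sum_jf_j^2(1-t^j)\,dt\le\int_{1-h}^1(1-t)\,dt.$$
Letting $h\to0$, we get $\sum_jjf_j^2\le1$. This sum is the Dirichlet form of $f$. It equals
$$\iint\Big(\frac{f(y)-f(y')}{y-y'}\Big)^2\gamma_1(dy)\gamma_1(dy')$$
for matrices, and the squared Gaussian Sobolev seminorm for vectors. Both are infinite, because $f$ jumps inside the support of $\gamma_1$.

This contradiction shows that $\mathsf E(w^2,\xi)>0$. By continuity, $\alpha_*(\xi)<w^2$, which proves (iii). ∎
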